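# The fraction of regular motion in the standard map: a sharp envelope at large nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fraction $\rho(K)$ of initial conditions of the 2-dimensional standard map for which the Smaller Alignment Index (SALI) does not decay exponentially. Computations show narrow peaks of $\rho$ that recur periodically in the nonlinear parameter $K$. Let $d$ be the distance from $K$ to the nearest multiple of $\pi$. We prove that for every large $K$ outside windows $d=O(1/K)$,
$$\rho(K)\le \frac{K^{-3+\varepsilon}}{1+Kd^2}.$$
In particular $\rho(K)\le K^{-4+\varepsilon}$ when $d$ is bounded below. Up to the factor $K^\varepsilon$, a family of period-three islands attains this envelope at every scale $K^{-1/2}\lesssim d\lesssim1$. It follows that peaks of height $K^{-2}$ occur only inside the windows, and that the integral of $\rho$ over one period of $K$ has exact order $K^{-3}$.

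## 1. Introduction

A conservative system usually has both regular and chaotic orbits, and a basic question about its global dynamics is how much of the phase space each kind occupies. Chaos indicators such as the SALI [2] give numerical answers. Proving an upper bound for the regular part is harder, because it must account for islands of every period and size.

Manos, Skokos, Athanassoula and Bountis [1] used the SALI to compute the regular fraction $\rho(K)$ of the standard map for $180\le K\le200$. They found narrow peaks recurring with period $2\pi$ (see also [4]). Chirikov [3] had predicted islands of area $K^{-2}$ in parameter intervals of length $K^{-1}$, and these islands are described by conservative Hénon maps [5]. Nieto, Capeáns and Sanjuán [6] confirmed both exponents numerically, as well as the law $K^{-3}$ for the volume of these islands in the product of phase and parameter space. None of these studies bounds the rest of the regular set.

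On the rigorous side, Duarte [7] showed that islands are abundant for a residual set of large parameters, and De Simoi [8] controlled the parameters with islands of cyclicity one. Carleson conjectured that most large parameters have no islands. Ergodicity for most parameters of a closely related family was announced in [9], but the later literature treats these questions as open. Positive area of the chaotic set was proved only in 2026, by OpenAI [10]. Slijepčević [11] then obtained $\rho(K)=O(1/\ln K)$, the best bound we have found in the literature.

Here we replace this logarithmic bound by a power law with sharp exponents, which also resolves the dependence on $K$ between the peaks. We take one theorem from each of the preprints [10] and [11]. The new steps are a reduction to orbit segments of bounded length, with error $K^{-4+\varepsilon}$, and a sharp estimate for the area of such segments.

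In Section 2 we relate the SALI to the growth of deviation vectors and state the two quoted theorems. In Section 3 we prove the upper bound. In Section 4 we construct islands that attain it and derive the $K^{-3}$ law. Section 5 contains our conclusions.

## 2. The SALI and the growth of deviation vectors

The standard map $y'=y+\frac K{2\pi}\sin2\pi x$, $x'=x+y'$ (mod 1) is equivalent to
$$x_{t+1}+x_{t-1}=\phi(x_t)\pmod 1,\qquad \phi(x)=2x+\tfrac K{2\pi}\sin2\pi x. \tag{1}$$
We write $\mathbb P$ for the invariant area in the variables $(x_0,x_1)$. It is also invariant under the time reversal $x_t\mapsto x_{1-t}$. Put
$$v(x)=\phi'(x)=2+K\cos2\pi x,\qquad v_t=v(x_t),\qquad M=K+4 .$$
Deviations from an orbit satisfy
$$u_{t+1}+u_{t-1}=v_tu_t. \tag{2}$$
Let $\vec u_t=(u_{t+1},u_t)$, and let $T_{s,t}$ be the matrix taking $\vec u_s$ to $\vec u_t$. It has determinant one, and $\|T_{s,t}\|=\|T_{t,s}\|\le M^{|t-s|}$. The largest Lyapunov exponent $L_1$ exists almost everywhere and is the same in both time directions.

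The SALI of two deviation vectors is the smaller of the norms of the sum and the difference of their unit vectors. It lies between $|\sin\alpha|$ and $\sqrt2|\sin\alpha|$, where $\alpha$ is their angle. Since area is preserved, generic initial vectors give $\mathrm{SALI}(n)=e^{-2L_1n+o(n)}$. The fraction of orbits without exponential decay is therefore
$$\rho(K)=\mathbb P(L_1=0).$$

Let $t\mapsto D_{s,t}$ be the solution of (2) with $D_{s,s}=0$ and $D_{s,s+1}=1$. Then $D_{t,s}=-D_{s,t}$ and $D_{t-1,t+1}=v_t$. Because the solutions of (2) form a plane,
$$D_{i,s}\,\mathrm dx_t=D_{i,t}\,\mathrm dx_s-D_{s,t}\,\mathrm dx_i,\qquad D_{i,j}D_{s,t}=D_{i,t}D_{s,j}-D_{i,s}D_{t,j}. \tag{3}$$

We use the following two results, valid for all large $K$ with constants independent of $K$.

**Theorem A** ([10, cancellation estimate]; also proved in [11]). *There are $\delta,\gamma,C>0$ such that for all $r\in\mathbb Z$ and $n\ge1$ the event*
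$$\|T_{r,r-n}\|,\ \|T_{r,r+n}\|\ge M^{(1-\delta)n},\qquad \|T_{r-n,r+n}\|\le M^{\delta n} \tag{4}$$
*has probability at most $Ce^{-\gamma n}$.*

**Theorem B** ([11, main theorem], with Pesin's formula). $\int L_1\,\mathrm d\mathbb P\ge\ln M-C$.

Decreasing $\delta$ shrinks the event (4), so we assume $\delta\le1/4$.

## 3. Global dynamics of the 2D standard map

### 3.1 The upper bound

Let $d=\operatorname{dist}(K,\pi\mathbb Z)$, and let $C_1$ be a large absolute constant. If $Kd\le C_1$, let $Q_K$ be the union of the four squares in which $x_0$ and $x_1$ both lie within $C_1/K$ of $\{\pm1/4\}$. If $Kd>C_1$, let $Q_K$ be empty.

**Theorem 1.** *Fix $0\le c<1$ and $\varepsilon>0$, and let $Z_K=\{L_1\le c\ln K\}$. For every sufficiently large $K$,*
$$\mathbb P(Z_K\setminus Q_K)\le\frac{K^{-3+\varepsilon}}{1+Kd^2}.$$

The case $c=0$ bounds $\rho(K)$. For $c>0$ the theorem also covers weakly chaotic orbits.

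For the proof, fix $\beta=\min\{\delta/40,(1-c)/2\}$ and a sufficiently small $\eta\le\beta/16$. Put
$$\Lambda=K^\eta,\qquad R=\lceil6/\eta\rceil,\qquad G=\lceil128R/\beta\rceil .$$
A time $t$ is *soft* if $|v_t|\le K/\Lambda$. Constants $C$ may depend on $\beta$, $\eta$ and any length declared fixed, but not on $K$. We always take $K$ large in terms of these quantities.

### 3.2 Orbit segments of bounded length

Taking $x_t\in[0,1)$, write (1) as $x_{t+1}+x_{t-1}=\phi(x_t)-m_t$. We call the integers $m_t$ *labels*. A *cell* is a set of orbit segments of fixed length, with given labels, that satisfy a bounded number of inequalities in the $x_t$, $v_t$ and $D_{s,t}$.

Regard $K$, the labels and the constants in these inequalities as real parameters. Cells then form definable families in the o-minimal structure $\mathbb R_{\rm an}$ [12]. This has two consequences, both uniform in the parameters.

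**(O1)** The range of a definable function on a cell has boundedly many components. The finite fibres of a definable map have bounded cardinality.

**(O2)** If smooth definable functions satisfy $|\mathrm df|\le A_1|\mathrm dg_1|+A_2|\mathrm dg_2|$ at the points of a cell $E$, then the measures of their ranges satisfy
$$|f(E)|\le C\bigl(A_1|g_1(E)|+A_2|g_2(E)|\bigr).$$

Statement (O1) is uniform finiteness. For (O2), choose a definable section $f(E)\to E$. Split its domain into boundedly many points and intervals on which it is $C^1$ and $g_1,g_2$ are monotone along it, and integrate. This use of bounded complexity is in the spirit of Yomdin [13].

**Lemma 1.** *Fix $i<j$. Let $E$ be a set of orbits on which $x_i$ and $x_{i+1}$ lie in given intervals of length $\ell\le1$, and $|D_{i,t}|\le D$ for $i<t\le j$. Assume either that $x_i$ is constant on $E$, or that*
$$|D_{s,t}|\le|D_{i,s}|+|D_{i,t}|\qquad(i<s<t\le j). \tag{5}$$
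*Then at most $C(\ln K)^C(1+D\ell)$ label sequences $(m_t)_{i<t<j}$ occur on $E$.*

*Proof.* Call $t>i$ a *record* if $|D_{i,t}|\ge|D_{i,s}|$ for $i<s\le t$. At the cost of a factor $C(\ln K)^C$, fix the record times and fix the record values up to a factor 2.

Let $s$ be the last record up to time $t$, and let $T$ be its size. We show by induction that $E$ is covered by $O(\max(1,T\ell))$ cells on $[i,t]$, on each of which the range of $x_s$ has measure at most $\min(1,T\ell)$. This is clear for $t=i+1$.

Let $T'$ be the size of the last record up to time $t+1$. Add to each cell the assumed inequalities on $D_{\cdot,t+1}$, which depend only on $x_i,\dots,x_t$. By (3), along the cell,
$$|\mathrm dx_{t+1}|\le C(T'/T)\bigl(|\mathrm dx_s|+|\mathrm dx_i|\bigr).$$
Hence $\phi(x_t)-x_{t-1}$ ranges over boundedly many intervals, of total length at most $C(T'/T)\min(1,T\ell)$.

If $t+1$ is not a record, this allows only boundedly many labels $m_t$. If it is a record, cut the range at the integers and into intervals of length at most $\min(1,T'\ell)$. The number of parts is $O\bigl(\max(1,T'\ell)/\max(1,T\ell)\bigr)$, as required. ∎

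**Lemma 2.** *Fix $n$. Outside a set of area $O(K^{-5})$, the sequence $D_{0,t}$ has no $R$ soft records $t_1<\dots<t_R\le n$ with $|D_{0,t_{r+1}}|\ge\Lambda|D_{0,t_r}|$ for all $r<R$.*

*Proof.* Fix $x_0$, the times $t_r$, and dyadic numbers $T_r$ with $T_r\le|D_{0,t_r}|<2T_r$. Suppose the admissible $x_1$ are covered by intervals of length $1/(\Lambda T_{r-1})$. For $r=1$ use the unit interval.

Cover these by intervals of length $1/T_r$, which multiplies the total length by at most 3. In each new interval, Lemma 1 allows $C(\ln K)^C$ label sequences before time $t_r$. In each resulting cell, $x_{t_r}$ lies in a set of measure $O(1/\Lambda)$ and $|\partial x_{t_r}/\partial x_1|\ge T_r$. By (O1) and (O2), $x_1$ lies in boundedly many intervals of length $1/(\Lambda T_r)$.

Each step thus multiplies the total length by at most $C(\ln K)^C/\Lambda$. Since $\Lambda^R\ge K^6$, summing over the choices and integrating in $x_0$ proves the lemma. ∎

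Let $\Delta_n=n-\log_M\|T_{0,n}\|$ be the loss of growth over $n$ steps, and put $p_K=\Lambda K^{-2}\ln K$.

**Lemma 3.**

*(a) For fixed $n$, the probability that $[1,n]$ contains more than $8R$ soft times is $O(p_K)$.*

*(b) For all $n\ge G$, we have $\mathbb P(\Delta_n\ge\beta n/2)\le Cnp_K$, with $C$ independent of $n$.*

*(c) Let $B=(R+1)(2G+2)$ and fix $n$. Outside a set of area $O(K^{-5})$, the following holds. If every $2G$ consecutive times in $[-n,n]$ include a soft one, then*
$$|D_{s,t}|\le M^B\qquad(|s|,|t|\le n). \tag{6}$$

*Proof.* (a) The variables $x_t,x_{t+1}$ are independent and uniform, and $\mathbb P(|v_t|\le y)\le Cy/K$. Therefore $\mathbb P(|v_tv_{t+1}|\le\Lambda)\le Cp_K$. We may thus assume
$$|v_tv_{t+1}|>\Lambda\qquad(1\le t\le n). \tag{7}$$
The ratios $r_t=D_{0,t+1}/D_{0,t}$ satisfy $r_1=v_1$ and $r_t=v_t-1/r_{t-1}$. As in Worpitzky's criterion for continued fractions, induction gives $|r_t|\ge|v_t|/2$. Hence $|D_{0,t+2}|\ge(\Lambda/4)|D_{0,t}|$.

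It follows that if $t$ is not a record, then $|r_{t-1}|<1$, and so $t-1$ is a soft record. Thus $8R$ soft times give at least $4R$ soft records. Taking every fourth one produces the event of Lemma 2.

(b) Cover $[1,n]$ by blocks of length $G$ and apply (a) to each. Outside a set of area $Cnp_K$, condition (7) holds and the number of soft times is $k\le16Rn/G$. By (7) every $|v_t|$ is at least $1/M$, so
$$|D_{0,n+1}|\ge(K/2\Lambda)^nM^{-2k}.$$
This gives $\Delta_n\le2\eta n+2k<\beta n/2$.

(c) Suppose $|D_{s,t}|>M^B$ with $s<t$. For $1\le r\le R$, consider the first time after $s$ at which $|D_{s,\cdot}|\ge M^{r(2G+2)}$. It is a record, and it precedes $t$ by more than $2G$.

A record that is not soft is followed immediately by another record. So the first soft time from there on is a record, with value between $M^{r(2G+2)}$ and $M^{r(2G+2)+2G}$. Now apply Lemma 2 for each $s$. ∎

### 3.3 Loss of growth over long times

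Let $e_t=D_{0,t}$ and $N_p=\|\vec e_p\|$. Define
$$\sigma^+=\inf\{p\ge1:\ N_p<M^{(1-\beta)p}\},$$
and let $\sigma^-$ be the same quantity for the reversed orbit. Both are finite almost everywhere on $Z_K$. Both exceed $G$ if $[1-G,G]$ contains no soft time. Put
$$q=\mathbb P(\Delta_n\ge\beta n/2\text{ for some }n\ge G).$$

We first construct a contracted solution, in the manner of Benedicks and Carleson [14]. Assume
$$N_p\ge\tfrac12M^{(1-2\beta)p}\qquad(p\le n). \tag{8}$$
Let $g$ solve (2) with $g_0=1$, $g_1=0$, and let $\mu_p=\langle\vec g_p,\vec e_p\rangle/N_p^2$. Then $\|\vec g_p-\mu_p\vec e_p\|=1/N_p$. Applying one more step and projecting on $\vec e_{p+1}$ gives $|\mu_{p+1}-\mu_p|\le M/(N_pN_{p+1})$. So $\xi=g-\mu_ne$ satisfies $\xi_0=1$ and
$$\|\vec\xi_p\|\le N_p^{-1}+M^p|\mu_n-\mu_p|\le M^{-(1-7\beta)p}\qquad(1\le p\le n). \tag{9}$$
If $\sigma^+=\infty$, letting $n\to\infty$ gives a solution satisfying the final bound of (9) for all $p\ge1$.

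The next lemma adapts the idea of the "bridge estimate" of [10], which uses two transverse families of contracted curves. The stopping times and a covering argument let us treat all lengths at once.

**Lemma 4.** $\mathbb P(G\le\sigma^+<\infty,\ G\le\sigma^-<\infty)\le Cq^2$.

*Proof.* Lift (1) to the plane. For $1\le k\le p$, variation of constants gives
$$\partial\vec e_p/\partial v_k=e_k(\xi_k\vec e_p-e_k\vec\xi_p).$$
We have $|e_k|\le M^{k-1}$ and $|v'|\le2\pi M$. Wherever (8) holds, (9) therefore gives
$$\frac{\|\mathrm d\vec e_p\|}{N_p}\le C\sum_{k=1}^pM^{9\beta k}|\mathrm dx_k|\qquad(p\le n). \tag{10}$$

Let $z\in[0,1]^2$ have $\sigma^+=n\in[G,\infty)$. Since $N_n\ge N_{n-1}/M$ and $\beta G\ge2$, condition (8) holds at $z$ without the factor $\frac12$. Let $x_1=h(x_0)$ be the solution of $\mathrm dx_1/\mathrm dx_0=-\mu_n$ through $z$. With $w=M^{-3n/2}$, define the strip
$$S(z)=\{0\le x_0\le1,\ |x_1-h(x_0)|\le w\},$$
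and define $S^*(z)$ in the same way with $10w$.

Along the graph of $h$ we have $\mathrm dx_k=\xi_k\mathrm dx_0$, and on vertical segments $\mathrm dx_k=e_k\mathrm dx_1$. In both cases the integral of the right side of (10) within $S^*(z)$ is $o(1)$ as $K\to\infty$, uniformly in $n$. By continuity, (8) persists, $h$ exists on $[0,1]$ with slope $o(1)$, and
$$\vec e_p=\vec e_p(z)+o(N_p(z))\quad\text{on }S^*(z),\qquad p\le n .$$
In particular $\|T_{0,n}\|\le3N_n\le4M^{(1-\beta)n}$ on $S(z)$. So $\Delta_n\ge\beta n/2$ there.

Put $F=(x_{n+1},x_n)$ and $N=N_n(z)$. By (9), $F$ varies by $o(Nw)$ along the graph. Hence on $S^*(z)$,
$$\|F-F(z)\|=N\bigl(|x_1-h(x_0)|+o(w)\bigr). \tag{11}$$
Suppose a strip $S(z')$ with stopping time $n'\ge n$ meets $S(z)$. Comparing at a common point gives $N_n(z')=(1+o(1))N$. The same estimates for $z'$, at $p=n$, then give $\|F-F(z')\|\le(1+o(1))Nw$ on $S(z')$. So $\|F-F(z)\|\le4Nw$ on the connected set $S(z')$, and (11) implies $S(z')\subset S^*(z)$.

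Now select disjoint strips greedily, in order of increasing $n$. Their enlargements cover $\{G\le\sigma^+<\infty\}$. The selected strips lie in $[0,1]\times[-1,2]$, so their widths add up to at most $3q$.

The mirror images of the enlarged strips cover $\{G\le\sigma^-<\infty\}$. A nearly horizontal and a nearly vertical strip intersect in area at most a constant times the product of their widths. Summing over pairs proves the lemma. ∎

**Lemma 5.** $q\le CK^{-2+2\eta}$.

*Proof.* On almost every orbit with $L_1>0$ there is a solution $u$ of (2), unique up to a factor, that tends to zero as $t\to-\infty$. Put $\tau(t)=\log_M\|\vec u_t\|$. Its increments have modulus at most 1, and
$$\Delta_n\le\sum_{t=0}^{n-1}\bigl(1-\tau(t+1)+\tau(t)\bigr). \tag{12}$$
Where $L_1=0$, replace each summand by 1. The summands are then stationary and nonnegative, with mean $1-\int L_1\,\mathrm d\mathbb P/\ln M$. Theorem B and the maximal ergodic inequality give
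$$q\le C/\ln K. \tag{13}$$

Call a time $t$ *bad* if at least one of the following holds:

1. the orbit shifted by $t$ has $G\le\sigma^\pm<\infty$ for both signs;
2. the event (4) occurs with $r=t-n$ for some $n\ge G$;
3. there is a soft time within distance $2G$ of $t$.

At a time that is not bad, $\sigma^+$ or $\sigma^-$ is infinite. Put $\theta=\delta/100$. Call $t$ *clean* if bad times have density at most $\theta$ in every interval $(s,t]$. A clean time is not bad, so almost every orbit with $L_1=0$ has no clean times.

*Claim: $|u_{t+1}|>|u_t|$ at every clean time $t$.*

Suppose not. As there is no soft time near $t$, the inequality
$$\tau(s)-\tau(t)\ge(1-\delta/2)(t-s) \tag{14}$$
holds for $t-2G\le s\le t$. It fails as $s\to-\infty$. Let $s_0$ be the largest $s<t$ at which it fails, and put $l=t-s_0>2G$. Since $t$ is clean, some time $r\in(s_0,s_0+2\theta l]$ is not bad. Put $n=t-r$, so that $n\ge G$.

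Suppose $\sigma^-=\infty$ at $r$. By the uniqueness of $u$, the reversed form of (9), and (14),
$$\|\vec u_{r\pm n}\|\le M^{-(1-\delta/2)n}\|\vec u_r\|.$$
This gives the lower bounds in (4). Normalize $\|\vec u_r\|=1$, and take a solution $w$ such that $\vec w_r$ is a unit vector orthogonal to $\vec u_r$. Then
$$\|T_{r-n,r+n}\|\le\|\vec u_{r+n}\|\|\vec w_{r-n}\|+\|\vec w_{r+n}\|\|\vec u_{r-n}\|\le2M^{\delta n/2}.$$
So (4) holds and $t$ is bad, a contradiction.

Suppose instead that $\sigma^+=\infty$ at $r$. Write $u=u_r\xi+\alpha e$, with $\xi$ and $e$ based at $r$, and let $p=\lfloor n/2\rfloor$. Evaluating at $t$ gives
$$|\alpha|M^{(1-\beta)n}\le\|\vec u_t\|+|u_r|M^{-(1-7\beta)n}.$$
Evaluating at $r+p$ therefore gives
$$\|\vec u_{r+p}\|\le\tfrac32|u_r|M^{-(1-7\beta)p}+\tfrac12\|\vec u_t\|.$$
By (14), $\|\vec u_t\|\le\|\vec u_{r+p}\|$, so $\tau(r)-\tau(r+p)\ge(1-8\beta)p$. Adding (14) at $s=r+p$, we obtain
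$$\tau(s_0)-\tau(t)\ge(1-\delta/2)l+\delta p/4-2(r-s_0).$$
Since $p\ge l/3$ and $r-s_0\le\delta l/50$, inequality (14) holds at $s_0$. This contradiction proves the claim.

At a clean time $t$, the time $t+1$ is not soft, so the claim gives $\tau(t+1)-\tau(t)\ge1-2\eta$. By (12),
$$\Delta_n\le2\eta n+2\,\#\{t\in[0,n):t\text{ is not clean}\}. \tag{15}$$

Let $G'\ge2G$ be a constant, chosen below. Call a time *rare* if it satisfies condition 1 or 2, or if more than $8R$ soft times lie within distance $3G'$ of it. The event (4) forces a loss of growth of at least $n$ over $2n$ steps. So Lemmas 3 and 4 and Theorem A give
$$\mathbb P(0\text{ is rare})\le Cq^2+C\sum_{n\ge G}\min(np_K,e^{-\gamma n})+Cp_K\le Cq^2+CK^{-2+2\eta}.$$

Call the bad times that are not rare *sparse*. Any $2G'$ consecutive times contain at most $R'=8R(4G+1)$ sparse ones, and $R'$ does not depend on $G'$.

A time that is not clean ends an interval in which either rare times or sparse times have density above $\theta/2$. If $G'>4R'/\theta$, an interval of the second kind has length below $2R'/\theta$. We can therefore fix $G'$ so large that the times of the second kind have density at most $\beta/16$ in every interval of length at least $G'$.

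By (15), if $\Delta_n\ge\beta n/2$ with $n\ge G'$, then times of the first kind have density at least $\beta/8$ in $[0,n)$. Two applications of the maximal ergodic inequality bound the probability that this happens for some $n$ by $C\,\mathbb P(0\text{ is rare})$. Lemma 3(b) handles $G\le n<G'$. Thus
$$q\le Cq^2+CK^{-2+2\eta},$$
and by (13) the term $Cq^2$ can be absorbed on the left. ∎

By Lemmas 4 and 5, the points of $Z_K$ with no soft time in $[1-G,G]$ have area $O(K^{-4+4\eta})$. Since $Z_K$ is invariant, Lemma 3(c) yields the reduction to bounded times.

**Proposition 1.** *For each fixed $n$, all points of $Z_K$ outside a set of area $O(K^{-4+4\eta})$ satisfy (6). The exponent $B$ does not depend on $n$.*

### 3.4 Orbits with bounded growth

Write
$$x_t=\omega_t\Bigl(\frac14+\frac{X_t}{2\pi K}\Bigr)\pmod1,\qquad\omega_t=\pm1,\quad|X_t|\le\frac{\pi K}2 .$$
Then $v_t=2-K\sin(X_t/K)$, so $V_t:=1+|v_t|$ is comparable to $1+|X_t|$. Equation (1) becomes
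$$\omega_t\omega_{t+1}X_{t+1}+\omega_t\omega_{t-1}X_{t-1}=2X_t-\psi(X_t)+K(K-\pi j_t),\qquad j_t\in\mathbb Z, \tag{16}$$
where $\psi(X)=K^2(1-\cos(X/K))$ lies between $X^2/3$ and $X^2/2$.

Put $a=1+Kd$, and call $t$ *far* if $|X_t|>\sqrt K$. Equation (16) has three consequences, each valid in both time directions.

**(E1)** Always $a\le C(V_{t-1}+V_t^2+V_{t+1})$.

**(E2)** If $|X_{t-1}|,|X_t|,100\sqrt a\le H$, then $|X_{t+1}|\le H^2$. Indeed, $X_{t+1}$ has least modulus in its class modulo $\pi K$, so we may estimate it using the multiple of $\pi$ nearest to $K$.

**(E3)** If none of $t-1,t,t+1$ is far, then $\pi j_t$ is the multiple of $\pi$ nearest to $K$. If in addition $|X_t|\ge\max(|X_{t-1}|,100\sqrt a)$, then $|X_{t+1}|\ge2|X_t|$.

From now on $A\preceq A'$ means $A\le C\Lambda^bA'$ with an **absolute** exponent $b$. This notation absorbs fixed powers of $\ln K$.

**Proposition 2.** *Let $n=4\lceil2B/\eta\rceil+12$. The orbits that satisfy (6) and for which time $0$ is far have area $\preceq K^{-2}\min(K^{-1},a^{-2})$.*

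*Proof.* **Step 1: an extremal pair of times.** Let $D(k)$ be the maximum of $|D_{s,t}|$ over $|s|,|t|\le4k$. By (6) there is $1\le k<n/4$ with $D(k+1)\le\Lambda D(k)$. Choose $i<j$ in $[-4k,4k]$ with $|D_{i,j}|=D(k)=:D$.

Fix $k,i,j$, and fix $D$ and all $V_t$ with $|t|\le n$ up to factors of 2. There are $\preceq1$ such classes, so it suffices to bound the area $P$ of one class. Maximality and (3) give (5), and also its time-reversed form.

The solutions $u^{(i)}_t=D_{t,j}/D_{i,j}$ and $u^{(j)}_t=D_{i,t}/D_{i,j}$ are bounded by $\Lambda$ for $|t|\le4k+4$. By (2) and (3), for $|t|\le4k+3$,
$$|u_t^{(i)}|,\ |u_t^{(j)}|\preceq1/V_t,\qquad\mathrm dx_t=u_t^{(i)}\mathrm dx_i+u_t^{(j)}\mathrm dx_j. \tag{17}$$

Let $p\in\{i,j\}$ and $u=u^{(p)}$. Since $u_p=1$, we have $V_p\preceq1$. Let $p'$ be the neighbour of $p$ with the smaller value of $V_t$, let $p^*$ be the other neighbour, and let $p''=2p'-p$. Write $V'=V_{p'}$ and $V''=V_{p''}$. By (E1) and $D_{t-1,t+1}=v_t$,
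$$a\preceq V_{p^*}\preceq D,\qquad a\preceq V'^2+V''. \tag{18}$$
Equation (2) at $p$ and $p'$ reads $v_p=u_{p'}+u_{p^*}$ and $v_{p'}u_{p'}=1+u_{p''}$. Hence
$$|v_p|\preceq\frac1{V'},\qquad|v_pv_{p'}-1|\preceq\frac1{V''}+\frac{V'}a. \tag{19}$$

**Step 2: the area for one label sequence.** Let $b_1$ be a large absolute constant, and put
$$W_p=\begin{cases}a^{-1/2},&V'\le\Lambda^{b_1},\\[3pt]\min\Bigl(\dfrac1{V'},\ \dfrac1a+\dfrac1{V'V''}\Bigr),&V'>\Lambda^{b_1}.\end{cases}$$
In both cases (18) gives
$$W_p\preceq\min(1/V',a^{-1/2}). \tag{20}$$
We show that once the labels between $i$ and $j$ are fixed, $x_p$ lies in a set of measure $\preceq W_p/K$.

The ranges of $x_i$ and $x_j$ have measure $\preceq1/K$. By (17), (18), (O1) and (O2), $x_{p^*}$ lies in boundedly many intervals of length $\preceq1/(aK)$. In each interval replace $x_{p^*}$ by a constant $x^*$. This changes $v_{p'}=v(\phi(x_p)-x_{p^*})$ by $\preceq1/a$.

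Near each of $\pm1/4$, use $y=v(x_p)$ as the coordinate. We have $|y|\le2\Lambda$ and $|v'(x_p)|=(2\pi+o(1))K$. Define
$$J(y)=v(\phi(x_p)-x^*),\qquad F(y)=yJ(y)-1 .$$
Then $J'=\chi y$, where $\chi=v'(\phi(x_p)-x^*)/v'(x_p)$ satisfies $|\chi|\le2$. By (19), the admissible $y$ satisfy $|F(y)|\preceq1/V''+V'/a$.

If $V'>\Lambda^{b_1}$, then $|F'|=|J+\chi y^2|\ge V'/C$ at the admissible points. By (O2) they have measure $\preceq1/a+1/(V'V'')$. By (19) they also have measure $\preceq1/V'$.

If $V'\le\Lambda^{b_1}$, then $|J|\preceq1$ and, by (18), $|F|\preceq1/a$. Either $a\preceq1$, and there is nothing to prove, or $|F|\le1/2$, which forces $1\preceq|y|$. Both arguments of $v'$ in $\chi$ lie within $\preceq1/K$ of $\pm1/4$. Since $v''=-4\pi^2(v-2)$, it follows that $|\chi|=1+o(1)$ and $|\chi'|\preceq K^{-2}$. Therefore
$$|F''|=|3\chi y+\chi'y^2|\ge|y| .$$
The set where $|F|\preceq1/a$ and $1\preceq|F''|$ consists of boundedly many intervals, each of length $\preceq a^{-1/2}$. This proves the assertion about $x_p$.

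The map $(x_i,x_{i+1})\mapsto(x_i,x_j)$ has Jacobian $D_{i,j}$, and by (O1) it has bounded multiplicity on a cell. So each label sequence contributes area $\preceq W_iW_j/(K^2D)$.

By time reversal we may assume $W_i\ge W_j$. From now on $W$, $V'$ and $V''$ refer to $p=i$. If the possible pairs $(x_i,x_{i+1})$ are covered by $\nu$ squares of side $\ell\le1$, Lemma 1 gives
$$K^2P\preceq\nu\,(D^{-1}+\ell)\,W^2. \tag{21}$$

The point $x_{i'}$ lies within $CV'/K$ of $\pm1/4$. Both $x_i$ and $\phi(x_i)=x_{i-1}+x_{i+1}$ lie in two intervals of length $\preceq1/K$. So we can always take $\ell=V'/M$ and $\nu\preceq1$, which gives
$$K^2P\preceq\frac{W^2}D+\frac{V'W^2}K. \tag{22}$$

**Step 3: $K^2P\preceq1/K$.** By (20), the second term of (22) is $\preceq1/K$. For the first, put $H=\max(100\sqrt a,|X_i|,|X_{i'}|)$. Then $H\preceq1/W$, so it suffices to prove $K/H^2\preceq D$.

This is trivial if $H>\sqrt K$. Otherwise neither $i$ nor $i'$ is far. Move from this pair towards time $0$, say forwards; the other direction is symmetric. Let $r$ be the first time with $|X_r|>H$, and let $s\ge r$ be the first far time.

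By (E3), $|X_t|$ increases on $[r,s]$. By (E2), $|X_r|\le H^2$ and $|X_{t+1}|\le X_t^2$ for $r\le t<s$. Consequently
$$\Lambda D\ge|D_{r-1,s+1}|\ge\prod_{t=r}^s(|v_t|-1)\ge\frac1C\prod_{t=r}^s|X_t|\ge\frac{X_s^2}{C|X_r|}\ge\frac K{CH^2}.$$

**Step 4: $K^2P\preceq a^{-2}$.** If $W\le2/a$, this follows at once from (22). If $V'\preceq1$, it follows from (22), because $W^2\preceq1/a$, $a\preceq D$ and $a\le2K$.

In the remaining case $V'>\Lambda^{b_1}$ and $W>2/a$. Then $V'V''<a$ and $W\le2/(V'V'')$. By (18), $a\preceq V'^2+a/V'$. So either $V'\preceq1$, which has been treated, or $a\preceq V'^2$.

In the latter case we use a finer cover. The point $x_{i'}$ lies in boundedly many intervals of length $O(V'/K)$, on which $|\phi'|$ is comparable to $V'$. Its image $\phi(x_{i'})=x_i+x_{i''}$ (mod 1) lies within $\preceq V''/K$ of $\frac12\mathbb Z$. So $x_{i'}$ is covered by $\preceq1+V'^2/K$ intervals of length $\ell=V''/(MV')$.

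By (19), $x_i$ and $\phi(x_i)$ are covered by $\preceq1$ intervals of this length. Hence (21) applies with $\nu\preceq1+V'^2/K$, and
$$K^2P\preceq\Bigl(1+\frac{V'^2}K\Bigr)\Bigl(\frac1D+\frac{V''}{KV'}\Bigr)\frac1{(V'V'')^2}\le\Bigl(\frac1{V'^2}+\frac1K\Bigr)\Bigl(\frac1D+\frac1K\Bigr)\preceq a^{-2}.\qquad∎$$

### 3.5 Proof of Theorem 1

Since $d\le\pi/2$, Propositions 1 and 2 give
$$\mathbb P(Z_K\cap\{0\text{ is far}\})\preceq\frac{K^{-3}}{1+Kd^2}.$$
Let $N=\lceil\ln^2K\rceil$. By invariance, the same bound holds for the points of $Z_K$ that have a far time in $[-2N,2N]$.

Consider an orbit with no far time in that interval. Then $|X_t|\le100\sqrt a$ for $|t|\le N+1$. Otherwise (E3), applied repeatedly in one of the two directions, would produce a far time within $O(\ln K)$ steps.

If $Kd\le C_1$, this bound places the initial point in $Q_K$.

If $Kd>C_1$, equation (16) gives $X_t^2/2\ge Kd-400\sqrt a$. For large $C_1$ this implies $|X_t|\ge200$ for $|t|\le N$. Fix $x_0$, and fix $\omega_t$ and the sign of $X_t$ for $0\le t\le N+1$. By the mean value theorem, the difference of two such orbits solves a recurrence of the form (2) with coefficients of modulus at least 100. So $x_1$ is confined to an interval of length $99^{-N}$. These orbits therefore have total area at most $4^{N+2}99^{-N}\le K^{-5}$.

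The exponent of $\Lambda=K^\eta$ hidden in $\preceq$ is absolute. Choosing $\eta$ small in terms of $\varepsilon$ completes the proof. ∎

## 4. Application to the recurrent islands of stability

### 4.1 Two families of islands

**Theorem 2.** *There are constants $c_1,C_2>0$ such that the following hold for all large integers $j$.*

*(a) If $|K(K-2\pi j)-\frac12|\le c_1$, then $\rho(K)\ge c_1K^{-2}$.*

*(b) For every $d_0\in[C_2j^{-1/2},\frac12]$ there is $d\in[d_0,2d_0]$ such that $K=2\pi j+d$ satisfies $\rho(K)\ge c_1K^{-4}d^{-2}$.*

Part (a) is the known accelerator-mode island [3, 5], included for completeness. Part (b) shows that Theorem 1 is sharp up to $K^\varepsilon$. Its limiting map is a cubic Hénon map, of the kind known to arise near cubic homoclinic tangencies [15].

*Proof.* Consider the area-preserving recurrence
$$U_{n+1}+U_{n-1}=U_n+\alpha_2U_n^2+\alpha_3U_n^3. \tag{23}$$
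The origin is elliptic with rotation angle $\pi/3$, so there is no resonance of order at most 4. For $U=r\cos\vartheta+O(r^2)$, the second-order term is $\alpha_2r^2(\frac12-\frac14\cos2\vartheta)$. The resonant third-order term is then $\frac34(\alpha_2^2+\alpha_3)r^3\cos\vartheta$. So the first Birkhoff coefficient is nonzero when $\alpha_2^2+\alpha_3\ne0$.

In that case the KAM theorem [16] applies. Every analytic area-preserving map close enough to (23), on a fixed complex neighbourhood of the origin, has quasiperiodic invariant curves whose total area is bounded below by a positive constant. On these curves $L_1=0$.

Put $f(X)=2X-\psi(X)+K(K-2\pi j)$. Every real sequence with
$$X_{t+1}+X_{t-1}=f(X_t)\pmod{2\pi K}$$
gives an orbit $x_t=\frac14+X_t/(2\pi K)$ of (1).

(a) As $K\to\infty$ and $K(K-2\pi j)\to\frac12$, the recurrence for $U=X-1$ converges to (23) with $\alpha_2=-\frac12$ and $\alpha_3=0$. Areas are scaled by $(2\pi K)^{-2}$.

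(b) Let $K=2\pi j+d$ and $\kappa=(K\sin d)^{-1/2}$. Then $\kappa\to0$ uniformly for $d\in[d_0,2d_0]$. Define $X$, close to 3, by $f'(X)=-1-\kappa^2/2$, and put $Y=f(X)-X=Kd+O(1)$.

The period-three sequence $Y,X,X,Y,X,X,\dots$ is an orbit when
$$\frac{f(Y)-2X}{2\pi K}=-\frac K{2\pi}(1-\cos d)+O(1)$$
is an integer. The left side is continuous in $d$, and for large $C_2$ it varies by more than 1 on $[d_0,2d_0]$. So a suitable $d$ exists.

Let $(w,u,u',\bar w,\bar u)$ be the deviations from five successive terms $(Y,X,X,Y,X)$, with $u=O(\kappa)$ and $w=O(\kappa^3)$. Put
$$h(u)=f(X+u)-f(X)=-(1+\kappa^2/2)u-u^2/2+O(K^{-2}u^2).$$
Then $h(h(u))=u+\kappa^2u-u^3/2+O(\kappa^4)$. Using $f'(Y)=-\kappa^{-2}+O(1)$, we find
$$\begin{aligned}
u'&=h(u)-w,\\
\bar w&=h(u')-u=w+\kappa^2u-u^3/2+O(\kappa^4),\\
\bar u&=f(Y+\bar w)-f(Y)-u'=u-\kappa^{-2}\bar w+O(\kappa^2).
\end{aligned}$$
In the variables $u=\kappa U$ and $w=\kappa^3\Omega$, the third iterate of the map is therefore
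$$\bar\Omega=\Omega+U-U^3/2+O(\kappa),\qquad\bar U=U-\bar\Omega+O(\kappa),$$
uniformly on bounded complex sets. The limit is (23) with $\alpha_2=0$ and $\alpha_3=\frac12$. Areas are scaled by $\kappa^4/(2\pi K)^2$, which is comparable to $K^{-4}d^{-2}$. ∎

### 4.2 The regular fraction over one period

**Corollary.** *There is $C$ such that for all large $j$,*
$$\frac1{Cj^3}\le\int_{(2j-1)\pi}^{(2j+1)\pi}\rho(K)\,\mathrm dK\le\frac C{j^3}.$$
*The parameters outside the windows $Kd\le C_1$ contribute only $O(j^{-7/2+\varepsilon})$.*

*Proof.* Theorem 2(a) applies on a parameter interval of length comparable to $1/j$, which gives the lower bound. The windows have total length $O(1/j)$, and $Q_K$ has area $O(j^{-2})$. By Theorem 1, everything else contributes at most
$$Cj^{-3+\varepsilon}\int_0^\infty\frac{\mathrm ds}{1+js^2}=O(j^{-7/2+\varepsilon}).\qquad∎$$

## 5. Conclusions

For large $K$ we have bounded the whole regular set of the standard map, including islands of arbitrarily high period and any other orbits with zero exponent. Peaks of $\rho(K)$ of order $K^{-2}$ occur next to every large multiple of $2\pi$, and they can occur only within $O(1/K)$ of a multiple of $\pi$. Outside these windows the largest values are $K^{-3+o(1)}$, and at a fixed distance from $\pi\mathbb Z$ the regular fraction is at most $K^{-4+o(1)}$. Thus the recurrent peaks seen with the SALI in [1] persist as $K\to\infty$, and the $K^{-3}$ law observed in [6] for two families of islands holds for the total regular fraction.

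The results are asymptotic. Their threshold in $K$ is at least that of [11], which is far above the range computed in [1]. We have not treated the 4-dimensional map or the galactic models of [1], and we do not decide whether $\rho(K)$ vanishes for most $K$.
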